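# A PTAS for Weighted Matroid Matching by Sweeping the Weight Levels

Claude

*Autonomous unpublished manuscript*

## Abstract

Lee, Sviridenko and Vondrák (2010) gave a polynomial-time approximation scheme (PTAS) for unweighted matroid matching in general matroids and asked for one in the weighted case. We answer this question. For every integer $s\ge1$ we give a deterministic $(1+1/s)$-approximation that makes $O(r^sn^s)$ independence queries, where $n$ is the number of pairs and $r$ is the maximum size of a matching. The exponent of $n$ is optimal. The same algorithm is a $(k-1+1/s)$-approximation for weighted matroid $k$-parity.

We also answer a question of Bérczi, Király, Yamaguchi and Yokoi on geometrically separated weights. Finally, we show that every local optimum for large constant-size swaps is nearly optimal, which gives a $(2+\varepsilon)$-approximation for monotone submodular objectives.

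## 1. Introduction

An instance of **matroid $k$-parity**, for $k\ge 2$, consists of:

- a matroid $(V,\mathcal I)$, given by an independence oracle;
- a partition $E$ of $V$ into $n$ *blocks*, each of size at most $k$;
- weights $w:E\to\mathbb R_{\ge0}$.

For $X\subseteq E$, let $V(X)$ be the union of the blocks in $X$. The set $X$ is *feasible* if $V(X)\in\mathcal I$. We seek a feasible set of maximum weight. Let $\mathcal F$ be the family of feasible sets, and let $r\ge1$ be their maximum size.

The case in which all blocks are pairs is **matroid matching**, also called matroid parity. Lawler introduced it as the common generalization of graph matching and matroid intersection. Overlapping blocks reduce to disjoint blocks by taking parallel copies of elements [13].

### 1.1 Previous results

Exact matroid matching needs exponentially many queries in general matroids [11, 15]. For represented linear matroids it is solvable in polynomial time, by Lovász [15] without weights and by Iwata and Kobayashi [10] with weights.

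For general matroids and unit weights, Lee, Sviridenko and Vondrák [13] gave a PTAS. It uses swaps of size $5^{\Theta(1/\varepsilon)}$ and so takes time $n^{2^{O(1/\varepsilon)}}$. Swaps of size $\lceil1/\varepsilon\rceil$ were recently shown to suffice when the matroid is linear [20].

A PTAS for the weighted problem was left open in [13]; see also [19, Section 1]. Soto [19] obtained one for strongly base orderable matroids. For general matroids, the best ratio known to us is the factor $2$ of the greedy algorithm.

For weighted $k$-parity, greedy has ratio $k$. Singer and Thiery [17] obtained $(k+1)/(2\ln2)$, and Feldman and Ward [7] obtained $(k+1)\ln2+\varepsilon$. Both exceed $2$ at $k=2$. Singer and Thiery [18] then reached $k/2+o(k)$, even for monotone submodular objectives, and left small $k$ open. The ratio $k-1+\varepsilon$ was known for the special case of $k$-matroid intersection [14].

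### 1.2 New results

**Theorem 1.** For all integers $k\ge2$ and $s\ge1$, a deterministic algorithm finds a feasible set $M$ such that
$$w(C\setminus M)\le\Big(k-1+\frac1s\Big)\,w(M\setminus C)\qquad\text{for every }C\in\mathcal F .$$
It makes $O(r^s n^{(k-1)(s-1)+1})$ independence queries and $O(ks)$ arithmetic operations on weights per query.

In particular, **weighted matroid matching has a $(1+1/s)$-approximation with $O(r^sn^s)$ queries, and hence a PTAS.**

Even for unit weights, this improves the running time from $n^{2^{O(1/\varepsilon)}}$ to $n^{O(1/\varepsilon)}$. The classical hard instances show that the factor $n^s$ is necessary (Proposition 8).

For $k=3,4,5$, the theorem improves the ratios $2.77,\ 3.47,\ 4.16$ of [7] to $2+\varepsilon,\ 3+\varepsilon,\ 4+\varepsilon$. It gives no improvement for large $k$.

The remaining results concern matroid matching. A *level* is the set of all pairs of one weight. The *profile* of a set lists how many pairs it has in each level, heaviest level first. A feasible set is *lex-maximal* if its profile is lexicographically largest.

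**Theorem 2.** Let all weights be positive.

(a) If any two distinct weights differ by a factor of at least $\beta>1$, then every lex-maximal set is a $\max\{1,2/\beta\}$-approximation.

(b) For arbitrary positive weights there is a random feasible set with the following property. For every $j$, its $j$ heaviest pairs (all of them, if it has fewer) have expected weight at least $\frac1{\ln4}\max\{w(C):C\in\mathcal F,\ |C|\le j\}$.

Bérczi, Király, Yamaguchi and Yokoi [2] proved (a) for graph matching and matroid intersection, and asked about matroid parity. Part (b) is an existence statement. It extends a theorem of Matuschke, Skutella and Soto [16] to all matroid matching instances.

Call $A\in\mathcal F$ *$s$-locally optimal* if $w(C)\le w(A)$ for every $C\in\mathcal F$ with $|C\setminus A|\le s$.

**Theorem 3.** If $s\ge625$ and $A$ is $s$-locally optimal, then
$$w(C\setminus A)\le e^{340/\sqrt s}\,w(A\setminus C)\qquad\text{for every }C\in\mathcal F.$$

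**Corollary 4.** Maximizing a nonnegative monotone submodular function under a matroid matching constraint has a deterministic $(2+\varepsilon)$-approximation in time $n^{O(1/\varepsilon^2)}$.

Greedy gives ratio $3$ for this problem [8]. The ratio $2+\varepsilon$ was known for the intersection of two matroids [14] and for strongly base orderable matroids [6].

### 1.3 The approach and its sources

Our algorithm resembles the level method that Anand, Baswana, Gupta and Sen [1] use for dynamic graph matching. They divide the weights into randomly shifted geometric levels and require only unweighted maximality on each level. They then merge the levels from the top down, keeping an invariant that charges every rejected edge to the current solution. The method loses a constant factor because the levels have positive width and because a lower level can never overturn a higher one.

We also sweep from the top down, but avoid both losses. The level $\lambda$ falls continuously, and each block is credited with the part of its weight that lies above $\lambda$. At each level we perform only short augmentations that increase cardinality. An augmentation may evict earlier blocks once its credit is $\alpha$ times theirs, where $\alpha$ is the target ratio. For $s=1$ and rounded weights, this is exactly the merging procedure of [1]. Theorem 2 shows what the randomly shifted geometric levels themselves achieve for matroid matching.

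Singer and Thiery [18] also use a continuously falling threshold, with swaps that must gain a factor $\alpha$. They compare full weights, whereas we compare weights above the threshold. Our bias toward the current solution is in the spirit of relaxed optimality in scaling algorithms [9].

The difficulty is that general matroids have no alternating paths that can be cut into short feasible pieces. We use the edges of the polytope of feasible sets instead, and show that a long edge can never become profitable as the level falls. The adjacency argument was suggested by composition theorems for jump systems and their valuations [3, 12]. Our proof is elementary and does not use those theorems.

## 2. Adjacent feasible sets

We identify sets with their incidence vectors. A *face* of a set family $\mathcal G$ is the subfamily that maximizes some linear function. Two distinct members are *adjacent* if together they form a face, that is, if they span an edge of $\operatorname{conv}\mathcal G$. We use two standard facts about polytopes.

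**(P1)** A face of a face is a face. A nonempty subfamily obtained by fixing some coordinates to $0$ or $1$ is a face.

**(P2)** If $X$ lies in a face $\mathcal H$ and does not maximize a linear function $c$ on $\mathcal H$, then some $Y\in\mathcal H$ adjacent to $X$ has $c(Y)>c(X)$.

The first lemma describes the effect of forcing two coordinates to be equal.

**Lemma 5.** Let $\mathcal G\subseteq2^V$, let $p,q\in V$, and let
$$\mathcal G'=\{X\in\mathcal G:\ p\in X\iff q\in X\}.$$
Suppose that $X$ and $Y$ are adjacent in $\mathcal G'$. Then either they are adjacent in $\mathcal G$, or there is $Z\in\mathcal G$ such that:

1. $X\cap Y\subseteq Z\subseteq X\cup Y$;
2. $Z$ is adjacent in $\mathcal G$ to both $X$ and $Y$;
3. one of $p,q$ lies in $X\triangle Z$ and the other lies in $Z\triangle Y$.

*Proof.* Choose $c$ whose only maximizers on $\mathcal G'$ are $X$ and $Y$. Consider the face
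$$\mathcal H=\{Z\in\mathcal G:X\cap Y\subseteq Z\subseteq X\cup Y\}.$$
If $\mathcal H\subseteq\mathcal G'$, then $\{X,Y\}$ is a face of $\mathcal H$, and hence of $\mathcal G$.

Otherwise some member of $\mathcal H$ contains exactly one of $p,q$, say $p$. This forces $p,q\in X\triangle Y$. By symmetry we may assume that $p,q\in Y\setminus X$.

Let $\mathcal H_{ab}$ consist of the members of $\mathcal H$ whose coordinates at $(p,q)$ are $(a,b)$. Then $X$ is the unique maximizer of $c$ on $\mathcal H_{00}$, and $Y$ is the unique maximizer on $\mathcal H_{11}$. Perturb $c$ slightly so that both statements remain true and $c$ has a unique maximizer $Z$ on the nonempty family $\mathcal H_{10}$.

The family $\mathcal H_{00}\cup\mathcal H_{10}$ is a face. Change the coefficient $c_p$ so that $X$ and $Z$ have equal value. They are then the only maximizers on this face, so they are adjacent in $\mathcal G$. In the same way, changing $c_q$ on the face $\mathcal H_{10}\cup\mathcal H_{11}$ shows that $Z$ and $Y$ are adjacent. Properties 1 and 3 hold by construction. ∎

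**Lemma 6.** If $X$ and $Y$ are adjacent in the family $\mathcal F$ of a matroid $k$-parity instance, then
$$|Y\setminus X|\le(k-1)\,|X\setminus Y|+1 .$$

*Proof.* Call distinct sets $I,J\subseteq V$ *linked* if there is a set $N$ of vertex-disjoint edges, each joining $I\setminus J$ to $J\setminus I$, for which the following graph is connected. Its vertex set is $I\triangle J$. Its edges are those of $N$, together with all pairs of vertices that lie in a common block.

Start with $\mathcal G_0=\mathcal I$. Impose, one at a time, the conditions "$p\in I\iff q\in I$" for $p,q$ in a common block. This gives families
$$\mathcal G_0\supseteq\mathcal G_1\supseteq\dots\supseteq\mathcal G_t=\{V(X):X\in\mathcal F\}.$$
We show by induction on $i$ that adjacent members $I,J$ of $\mathcal G_i$ are linked.

*Base case.* Assume $|I|\le|J|$.

- If $|I|<|J|$, the augmentation axiom gives $y\in J\setminus I$ such that $I'=I+y$ and $J'=J-y$ are independent.
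- If $|I|=|J|$, apply symmetric basis exchange [4] in the truncation to rank $|I|$. It gives $x\in I\setminus J$ and $y\in J\setminus I$ such that $I'=I-x+y$ and $J'=J+x-y$ are independent.

In both cases $\mathbf 1_{I'}+\mathbf 1_{J'}=\mathbf 1_I+\mathbf 1_J$. So $I'$ lies in the face $\{I,J\}$, and therefore $I'=J$. Thus $I\triangle J$ is a single element or a single exchange, and $I,J$ are linked.

*Inductive step.* Apply Lemma 5. If $I,J$ are adjacent in $\mathcal G_{i-1}$, we are done. Otherwise we obtain $Z$ such that $I,Z$ are linked by some $N_1$ and $Z,J$ are linked by some $N_2$.

By property 1, the sets $I\triangle Z$ and $Z\triangle J$ partition $I\triangle J$, and $N_1\cup N_2$ consists of vertex-disjoint edges from $I\setminus J$ to $J\setminus I$. By property 3, the pair $pq$ joins the two connected graphs. So $I,J$ are linked.

Hence $V(X)$ and $V(Y)$ are linked by some $N$. Contracting each block gives a connected multigraph on $X\triangle Y$ with $|N|\le k|X\setminus Y|$ edges. Therefore
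$$|X\setminus Y|+|Y\setminus X|-1\le k\,|X\setminus Y|.\qquad∎$$

**Corollary 7.** In matroid matching, the sizes of adjacent feasible sets differ by at most one. Consequently, for every integer $i$, the slice $\{x\in\operatorname{conv}\mathcal F:x(E)=i\}$ is the convex hull of the feasible sets of size $i$.

*Proof.* For the first statement, apply Lemma 6 in both directions. A vertex of the slice is either a vertex of $\operatorname{conv}\mathcal F$, or lies on an edge whose ends have sizes strictly below and strictly above $i$. The first statement excludes the second case. ∎

## 3. The level sweep

Put $\alpha=k-1+1/s$. A **move** from $M\in\mathcal F$ is a set $C\in\mathcal F$ such that $S=C\setminus M$ and $T=M\setminus C$ satisfy
$$|T|<s,\qquad |S|=(k-1)|T|+1 .$$
Its **level** is
$$\ell(M,C)=\frac{w(S)-\alpha\,w(T)}{|S|-\alpha|T|}.$$
The denominator equals $1-|T|/s$, so it is positive.

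> **Algorithm.** Start with $M=\emptyset$. While there is a move from $M$ of positive level, replace $M$ by a move of highest level. Return $M$.

For $\lambda\ge0$, define the linear function
$$c_{M,\lambda}(e)=\begin{cases}\alpha\,(w(e)-\lambda)&\text{if }e\in M,\\ w(e)-\lambda&\text{if }e\notin M.\end{cases}$$
For any set $C$, with $S=C\setminus M$ and $T=M\setminus C$,
$$c_{M,\lambda}(C)-c_{M,\lambda}(M)=w(S)-\alpha w(T)-\lambda\,(|S|-\alpha|T|).\tag{1}$$
If $C$ is a move, then (1) has the same sign as $\ell(M,C)-\lambda$.

Say that $M$ is **stable at $\lambda$** if:

(i) $w(e)\ge\lambda$ for all $e\in M$; and

(ii) $M$ maximizes $c_{M,\lambda}$ over all of $\mathcal F$.

*Proof of Theorem 1.* The empty set is stable at $\max_e w(e)$. Suppose that the current set $M$ is stable at $\lambda\ge0$. Let $\mu$ be the maximum of $0$ and the levels of all moves from $M$. By (ii), $\mu\le\lambda$.

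*Step 1: $M$ is stable at $\mu$.* Condition (i) is clear. By (P2), it suffices to show that (1) is nonpositive at $\mu$ for every $C$ adjacent to $M$.

- If $|S|\le\alpha|T|$, then (1) does not increase when $\lambda$ is lowered to $\mu$. So it stays nonpositive.
- If $|S|>\alpha|T|$, then Lemma 6 gives
$$(k-1)|T|+|T|/s<|S|\le(k-1)|T|+1 .$$
Hence $|T|<s$ and $|S|=(k-1)|T|+1$. So $C$ is a move, and its level is at most $\mu$.

*Step 2: if $\mu>0$, the chosen move $M'$ is stable at $\mu$.* Its level is $\mu$, so $c_{M,\mu}(M')=c_{M,\mu}(M)$. Thus $M'$ also maximizes $c_{M,\mu}$. Since $\mathcal F$ is closed under taking subsets, a maximizer contains no block with a negative coefficient. This proves (i) for $M'$.

Now consider $c_{M',\mu}-c_{M,\mu}$. Its coefficients are:

- $(\alpha-1)(w(e)-\mu)\ge0$ on $M'\setminus M$;
- $-(\alpha-1)(w(e)-\mu)\le0$ on $M\setminus M'$;
- zero elsewhere.

So $M'$ maximizes this difference too. It therefore maximizes the sum $c_{M',\mu}$, which proves (ii).

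When the algorithm stops, $\mu=0$, and $M$ is stable at $0$ by Step 1. By (1), $w(C\setminus M)\le\alpha\,w(M\setminus C)$ for every $C\in\mathcal F$. In particular $w(C)\le\alpha\,w(M)$.

Every move increases $|M|$, so the algorithm searches for a move at most $r+1$ times. Each search tests at most
$$\sum_{t<s}\binom rt\binom n{(k-1)t+1}=O\big(r^{s-1}n^{(k-1)(s-1)+1}\big)$$
candidates. Each candidate takes one query and $O(ks)$ arithmetic operations. ∎

The matching lower bound is the argument of Lovász [15] and Jensen and Korte [11], applied at rank $2s$.

**Proposition 8.** Let $n\ge s$. Any randomized algorithm that returns a $(1+1/s)$-approximate matroid matching with probability at least $1/2$ needs at least $\frac12\binom ns-1$ queries in the worst case. This holds even for unit weights and $r\le s$.

*Proof.* For $H\subseteq E$ with $|H|=s$, declare the following sets independent: all sets of fewer than $2s$ elements, all $2s$-element sets that are not unions of pairs, and $V(H)$. These form a matroid; see [19, Section 3]. The only feasible set of size $s$ is $H$. Since $s/(1+1/s)>s-1$, the algorithm must return $H$.

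Fix the random bits of an algorithm that makes at most $q$ queries. Its run does not depend on $H$ until it queries $V(H)$. So it succeeds for at most $q+1$ choices of $H$. Averaging over $H$ and the random bits gives $q+1\ge\frac12\binom ns$. ∎

## 4. Geometric levels

From now on all blocks are pairs.

*Proof of Theorem 2(a).* Let the levels $E_1,E_2,\dots$ have weights $\omega_1>\omega_2>\cdots$, and let $A$ be lex-maximal. We start from an optimal set $C$ and change it until it has the profile of $A$.

Let $i$ be the first level on which the profiles differ. Then $|C\cap E_i|<|A\cap E_i|$. Let $\mathcal H$ consist of the feasible subsets of $C\cup E_1\cup\dots\cup E_i$ whose profile agrees with that of $A$ on levels $1,\dots,i-1$. This family is obtained by fixing coordinates to zero and then maximizing the first $i-1$ level counts in turn. So it is a face.

The face $\mathcal H$ contains both $C$ and $A\cap(E_1\cup\dots\cup E_i)$. By (P2), $C$ has a neighbor $C'\in\mathcal H$ with $q\ge1$ more pairs in level $i$.

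The set $C'$ has no new pairs lighter than level $i$, and $|C'|\ge|C|-1$ by Corollary 7. So it loses at most $q+1\le2q$ lighter pairs, each of weight at most $\omega_i/\beta$. Therefore
$$w(C)-w(C')\le(2/\beta-1)\,q\,\omega_i .$$

Replace $C$ by $C'$ and repeat. The profile increases lexicographically, so the process ends at a set of weight $w(A)$. The values of $q$ used at level $i$ sum to at most $|A\cap E_i|$. Hence the total loss is at most $\max\{0,2/\beta-1\}\,w(A)$. ∎

*Proof of Theorem 2(b).* We use the randomly shifted rounding of [1, 5], in the manner of [16]. Choose $\rho$ uniformly in $[0,1)$. Round each $w(e)$ down to the nearest number $\hat w(e)$ of the form $2^{i+\rho}$ with $i\in\mathbb Z$. Then
$$\mathbb E\,\hat w(e)=w(e)\int_0^12^{-x}\,dx=\frac{w(e)}{\ln4}.$$

Let $A$ be lex-maximal for $\hat w$, and let $A_j$ consist of its $j$ heaviest pairs. Then $A_j$ is lex-maximal among feasible sets of size at most $j$. Indeed, if such a set first exceeded $A_j$ at level $i$, then $A_j$ would have fewer than $j$ pairs in levels $1,\dots,i$. It would therefore agree with $A$ on those levels, contradicting the choice of $A$.

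The feasible sets of size at most $j$ form the instance obtained by truncating the matroid to rank $2j$. By (a) with $\beta=2$, the set $A_j$ maximizes $\hat w$ among them. So $w(A_j)\ge\hat w(A_j)\ge\hat w(C)$ for every feasible $C$ with $|C|\le j$. Take expectations. ∎

## 5. Local optima

We first show that two large disjoint solutions cannot be separated by a deep valley in a linear objective. We then show that a bad local optimum would produce such a valley.

### 5.1 There are no deep valleys

Suppose that $E$ is the disjoint union of feasible sets $A$ and $B$, where $|B|=m$ and $m-1\le|A|\le m+1$. Write $j(C)=|C\cap B|$. Call $v\in\mathbb R^E$ an **$\eta$-valley** if $v(A)=v(B)=m$ and
$$v(C)\le m-\eta\min\{j(C),\,m-j(C)\}\qquad\text{for all }C\in\mathcal F .$$

**Lemma 9.** If $m\ge625$ and $\eta=30/\sqrt m$, then there is no $\eta$-valley.

*Proof.* Choose an even integer $d$ with $4\sqrt m<d\le4\sqrt m+2$. Since $m\ge625$,
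$$2d+1\le m/3,\qquad d+2<\eta m/6,\qquad \eta d>120.\tag{2}$$
Let $J=[m/3,\,2m/3]$.

*Step 1: every $(\eta/2)$-valley $v$ determines a small slope.* Define
$$F_v(h,t)=\max\{v\cdot x:\ x\in\operatorname{conv}\mathcal F,\ x(E)=m-1-h,\ x(B)=t\}.$$
This function is jointly concave on its domain. We claim that
$$m-h-2\le F_v(h,t)\le m\qquad\text{for }0\le h\le2d\text{ and }t\in J.\tag{3}$$

The upper bound is immediate. For the lower bound, put $i=m-1-h$. By (2), $i\ge t$. Consider
$$x=\frac{i-t}{|A|}\,\mathbf 1_A+\frac tm\,\mathbf 1_B .$$
The two coefficients are nonnegative, and their sum is at most $\frac{m-1-t}{m-1}+\frac tm\le1$. Since $\emptyset\in\mathcal F$, we have $x\in\operatorname{conv}\mathcal F$. Also $v\cdot x\ge\frac m{m+1}(i-t)+t\ge i-1$. This proves (3).

Let $h\in\{0,\dots,d\}$. By Corollary 7, $F_v(h,\cdot)$ is the upper concave envelope of the points $(j(C),v(C))$ with $C\in\mathcal F$ and $|C|=m-1-h$. If $j(C)\in J$, then
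$$v(C)\le m-\eta m/6<m-d-2 .$$
By (3), such a point lies strictly below the envelope. Hence $F_v(h,\cdot)$ is affine on $J$. Call its slope $\sigma_h$.

Put $f_h=F_v(h,m/2)$ for $0\le h\le 2d$. For $1\le h\le d-1$, apply concavity to the points $(h-1,\frac m2\pm\frac m6)$ and $(h+1,\frac m2\mp\frac m6)$. This gives
$$\frac m6\,|\sigma_{h-1}-\sigma_{h+1}|\le2f_h-f_{h-1}-f_{h+1}.$$
Sum over $h$, keeping only the odd $h$ on the left. Since $d$ is even,
$$\frac m6\,|\sigma_0-\sigma_d|\le(f_1-f_0)-(f_d-f_{d-1}).$$

By (3), $f_1-f_0\le2$. By concavity and (3),
$$f_d-f_{d-1}\ge\frac{f_{2d}-f_{d-1}}{d+1}\ge-2 .$$
So $|\sigma_0-\sigma_d|\le24/m$. Inequality (3) at $h=0$ gives $|\sigma_0|\le6/m$. Writing $\sigma(v)=\sigma_d$, we conclude that
$$|\sigma(v)|\le30/m\qquad\text{for every $(\eta/2)$-valley }v.\tag{4}$$

*Step 2: a perturbation changes this slope too much.* Suppose that $v$ is an $\eta$-valley. Consider the maximal affine piece of $F_v(d,\cdot)$ that contains $J$. Its right endpoint comes from a feasible set $C$ of size $m-1-d$. This set has $j(C)\ge2m/3$, and it maximizes $v-\sigma(v)\mathbf 1_B$ on the slice $x(E)=m-1-d$.

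Since $|B\setminus C|\ge m-|C|>d$, we can choose $R\subseteq B\setminus C$ with $|R|=d$. Put
$$v'=v+\frac\eta2\Big(\frac dm\,\mathbf 1_B-\mathbf 1_R\Big).$$
Then $v'(A)=v'(B)=m$. For every set $X$, the quantity $\frac dm\,j(X)-|X\cap R|$ is at most $j(X)$. It is also at most $|R\setminus X|\le m-j(X)$. So $v'$ is an $(\eta/2)$-valley.

Let $\tau=\sigma(v)+\eta d/(2m)$. Then
$$v'-\tau\mathbf 1_B=\big(v-\sigma(v)\mathbf 1_B\big)-\frac\eta2\,\mathbf 1_R .$$
Since $C\cap R=\emptyset$, the set $C$ maximizes this function on the slice. So the concave function $t\mapsto F_{v'}(d,t)-\tau t$ attains its maximum at $j(C)\ge2m/3$. It is therefore nondecreasing on $J$, which means that $\sigma(v')\ge\tau$. By (2),
$$\sigma(v')-\sigma(v)\ge\frac{\eta d}{2m}>\frac{60}m .$$
This contradicts (4). ∎

### 5.2 Proof of Theorem 3

We may assume that all weights are positive. To see this, delete the zero-weight pairs outside $A$ and add $\delta>0$ to each weight in $A$. This preserves local optimality, and we can let $\delta\to0$ at the end.

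Put $\theta(t)=\exp(340/\sqrt{s+t})$. Among feasible sets $C\not\subseteq A$, let $B$ maximize
$$\theta(|C\setminus A|)\,\frac{w(C\setminus A)}{w(A\setminus C)}.\tag{5}$$
If there is no such set, there is nothing to prove. The denominators are positive, because no pair can be added to $A$. Let $m=|B\setminus A|$.

If $m\le s$, local optimality shows that the maximum of (5) is at most $\theta(0)$. Since $\theta\ge1$, the theorem follows. So suppose that $m>s$, and put $\eta=30/\sqrt m$.

Contract $V(A\cap B)$ and delete all pairs outside $A\cup B$. We may then assume that $E$ is the disjoint union of $A$ and $B$. Scale the weights on $A$ and on $B$ separately, obtaining positive weights $u$ with $u(A)=u(B)=m$.

Take a feasible set $C$, and write $j=|C\cap B|$ and $y=u(C\cap B)$. The choice of $B$ gives
$$\theta(j)\,y\le\theta(m)\,u(A\setminus C),$$
which also holds trivially when $j=0$. Moreover,
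$$\frac{\theta(j)}{\theta(m)}-1\ \ge\ \frac{340}{\sqrt{s+j}}-\frac{340}{\sqrt{s+m}}\ \ge\ \frac{170\,(m-j)}{(2m)^{3/2}}\ \ge\ 2\eta\,\frac{m-j}m .$$
Hence
$$u(C)=m+y-u(A\setminus C)\le m-2\eta\,\frac{y(m-j)}m .\tag{6}$$

By (6), every maximizer of $u$ has $j\in\{0,m\}$ and value $m$. Since $u$ is positive, $A$ and $B$ are the only maximizers. They are therefore adjacent, and Corollary 7 gives $m-1\le|A|\le m+1$.

Define $v(e)=u(e)$ on $A$, and $v(e)=u(e)+\eta\,(u(e)-1)$ on $B$. Then $v(A)=v(B)=m$. By (6) and $0\le y\le m$,
$$\begin{aligned}v(C)&\le m-2\eta\,\frac{y(m-j)}m+\eta\,(y-j)\\&=m-\eta\,\frac{y(m-j)+(m-y)j}m\\&\le m-\eta\min\{j,m-j\}.\end{aligned}$$
So $v$ is an $\eta$-valley, contradicting Lemma 9. ∎

### 5.3 Proof of Corollary 4

Let $f$ be the objective, given by a value oracle, and let $0<\varepsilon\le1$. Discard all pairs that are infeasible on their own. Choose $s=O(\varepsilon^{-2})$ with $s\ge625$ and $e^{340/\sqrt s}\le1+\varepsilon/2$. Put $\delta=\varepsilon/(2n)$.

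Start with $A$ equal to the best singleton. While some feasible $C$ satisfies
$$|C\setminus A|\le s,\qquad|A\setminus C|\le2s,\qquad f(C)>(1+\delta)f(A),$$
replace $A$ by $C$. The optimum is at most $n$ times the starting value. So there are $O(\delta^{-1}\log n)$ replacements, each found in time $n^{O(s)}$.

At termination,
$$f(C)\le(1+\delta)f(A)\qquad\text{for all }C\in\mathcal F\text{ with }|C\setminus A|\le s.\tag{7}$$
To see this, extend $V(C)$ by elements of $V(A)$ to an independent set of size at least $|V(A)|$. The extension misses at most $2s$ elements of $V(A)$. So the pairs that it contains form a feasible superset of $C$ that the algorithm has examined. Monotonicity gives (7).

Let $O$ be optimal, and restrict the instance to $A\cup O$. Order its pairs with those of $A$ first. Let $g(e)\ge0$ be the marginal value of $e$ with respect to all earlier pairs. By submodularity, $f(C)\ge f(\emptyset)+g(C)$ for all $C\subseteq A\cup O$. Equality holds for $C=A$ and for $C=A\cup O$.

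Define $w=g$ on $A$, and $w(e)=\max\{0,\,g(e)-\delta f(A)\}$ on $O\setminus A$. We claim that $A$ is $s$-locally optimal for $w$.

Suppose that a feasible $C$ has $|C\setminus A|\le s$ and $w(C)>w(A)$. Remove the zero-weight pairs of $C\setminus A$. At least one pair of $C\setminus A$ remains, so
$$g(C)\ge w(C)+\delta f(A)>g(A)+\delta f(A).$$
This contradicts (7).

Theorem 3 now gives
$$f(O)\le f(A\cup O)=f(A)+g(O\setminus A)\le f(A)+n\delta f(A)+(1+\varepsilon/2)\,g(A)\le(2+\varepsilon)f(A).\qquad∎$$

## 6. Open questions

We do not know whether the bound $1+O(1/\sqrt s)$ for arbitrary local optima can be improved to the $1+1/s$ achieved by the sweep. For small $k\ge3$, a gap remains between the weighted ratio $k-1+\varepsilon$ proved here and the unweighted ratio $k/2+\varepsilon$ of [13].

## References

1. A. Anand, S. Baswana, M. Gupta, S. Sen. Maintaining approximate maximum weighted matching in fully dynamic graphs. FSTTCS 2012.
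2. K. Bérczi, T. Király, Y. Yamaguchi, Y. Yokoi. Approximation by lexicographically maximal solutions in matching and matroid intersection problems. arXiv:2107.09897.
3. A. Bouchet, W. H. Cunningham. Delta-matroids, jump systems, and bisubmodular polyhedra. *SIAM J. Discrete Math.*, 1995.
4. R. A. Brualdi. Comments on bases in dependence structures. *Bull. Austral. Math. Soc.*, 1969.
5. L. Epstein, A. Levin, D. Segev, O. Weimann. Improved bounds for online preemptive matching. STACS 2013.
6. M. Feldman, J. Naor, R. Schwartz, J. Ward. Improved approximations for $k$-exchange systems. ESA 2011.
7. M. Feldman, J. Ward. Submodular maximization over a matroid $k$-intersection: multiplicative improvement over greedy. arXiv:2602.08473.
8. M. L. Fisher, G. L. Nemhauser, L. A. Wolsey. An analysis of approximations for maximizing submodular set functions II. *Math. Programming Study*, 1978.
9. H. N. Gabow, R. E. Tarjan. Faster scaling algorithms for general graph-matching problems. *J. ACM*, 1991.
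10. S. Iwata, Y. Kobayashi. A weighted linear matroid parity algorithm. STOC 2017; arXiv:1905.13371.
11. P. M. Jensen, B. Korte. Complexity of matroid property algorithms. *SIAM J. Comput.*, 1982.
12. Y. Kobayashi, K. Murota, K. Tanaka. Operations on M-convex functions on jump systems. *SIAM J. Discrete Math.*, 2007.
13. J. Lee, M. Sviridenko, J. Vondrák. Matroid matching: the power of local search. STOC 2010; *SIAM J. Comput.*, 2013.
14. J. Lee, M. Sviridenko, J. Vondrák. Submodular maximization over multiple matroids via generalized exchange properties. *Math. Oper. Res.*, 2010.
15. L. Lovász. The matroid matching problem. In *Algebraic Methods in Graph Theory* (Szeged, 1978), 1981.
16. J. Matuschke, M. Skutella, J. A. Soto. Robust randomized matchings. *Math. Oper. Res.*, 2018.
17. N. Singer, T. Thiery. Better approximation for weighted $k$-matroid intersection. STOC 2025; arXiv:2411.19366.
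18. N. Singer, T. Thiery. Submodular maximization over many matroids via ordered local search. arXiv:2607.00843.
19. J. A. Soto. A simple PTAS for weighted matroid matching on strongly base orderable matroids. LAGOS 2011; arXiv:1102.3491.
20. *A shortest augmenting path algorithm for linear matroid parity.* arXiv:2610.03030.
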